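\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cinf}{C^\infty}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Morita equivalence and Harish-Chandra bimodules]{Morita equivalence of Poisson manifolds and Harish-Chandra bimodules over star products}
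\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the algebraic relation that corresponds, under deformation quantization, to Xu's Morita equivalence of Poisson manifolds. To a star product we attach the monoidal category of its Harish-Chandra bimodules. Our main theorem says that two Poisson manifolds with Hausdorff symplectic groupoids are Morita equivalent if and only if these categories, for their Kontsevich star products, are related by a tensor equivalence that preserves commutativity modulo the deformation parameter. The manifolds may have different dimensions, and no integrality condition occurs. The condition on commutativity can be omitted when the generic isotropy groups are torsion-free, but not in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Xu \cite{Xu91} defined Morita equivalence of Poisson manifolds by analogy with ring theory, with symplectic dual pairs in the role of invertible bimodules. Since deformation quantization \cite{Kon03} turns Poisson manifolds into rings, one would like to know what becomes of Xu's relation when it is quantized. Versions of this question appear in \cite{Xu98,Lan,BOW}.

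Bursztyn, Ortiz and Waldmann \cite{BOW} gave one answer. They defined Morita equivalence for formal Poisson structures and classified those with zero classical limit. Together with \cite{BDW}, their theorem shows that the (complex) Kontsevich star products of $\pi_1$ and $\pi_2$ are Morita equivalent rings when $\lambda\pi_1$ and $\lambda\pi_2$ are equivalent in their sense through an integral $B$-field, and only then. This does not concern Xu's relation between $\pi_1$ and $\pi_2$ themselves, and no statement about categories of modules could. Indeed, Morita equivalent star products quantize isomorphic Poisson manifolds \cite{Bur}, whereas every simply connected symplectic manifold is Morita equivalent to a point. In this paper we show that Xu's relation is detected exactly by categories of \emph{bimodules}.

\medskip
\noindent\textbf{Main results and outline of the paper.}
We call a Poisson manifold $P$ \emph{integrable} if its source-simply-connected symplectic groupoid $\Sigma(P)$ exists and is Hausdorff. These are the Poisson manifolds on which Xu's relation, with Hausdorff bimodules, is defined. Let $A=(\Cinf(P)[[\lambda]],\star)$ be a real star product algebra on such a manifold. If $M$ is an $A$-bimodule without $\lambda$-torsion on which the two actions agree modulo $\lambda$, then the operators
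\[
m\mapsto\lambda^{-1}(f\cdot m-m\cdot f)
\]
make $M/\lambda M$ a Poisson module. We say that $M$ is a \emph{Harish-Chandra bimodule} if this Poisson module integrates to a representation of $\Sigma(P)$, possibly of infinite rank. These bimodules form a monoidal category $\HC(A)$ under $\otimes_A$. By a \emph{tensor equivalence} we mean a continuous $\R[[\lambda]]$-linear monoidal equivalence. It is \emph{semiclassical} if it preserves the class of algebras that are commutative modulo $\lambda$. The precise definitions are in Section~\ref{sec:HC}.

\begin{theorem}\label{thm:main}
Let $P_1$ and $P_2$ be integrable Poisson manifolds, with Kontsevich star product algebras $A_1$ and $A_2$. The following are equivalent.
\begin{itemize}
\item[(a)] $P_1$ and $P_2$ are Morita equivalent.
\item[(b)] There is a semiclassical tensor equivalence $\HC(A_1)\to\HC(A_2)$.
\end{itemize}
If the isotropy group of $\Sigma(P_1)$ is torsion-free at a dense set of points, they are also equivalent to:
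\begin{itemize}
\item[(c)] There is a tensor equivalence $\HC(A_1)\to\HC(A_2)$.
\end{itemize}
Without this assumption, \textup{(c)} does not imply \textup{(a)}, even for closed symplectic four-manifolds.
\end{theorem}

Thus the Morita class of a Poisson manifold can be read off from its quantization. We assume no regularity, properness or prequantizability. For example, a gauge transformation of an integrable Poisson structure by any compatible closed two-form is a Morita equivalence \cite{BR}, and so induces a tensor equivalence. The assumption on isotropy holds for duals of nilpotent Lie algebras, and whenever the open symplectic leaves are dense and have torsion-free fundamental groups. We make no claim about non-Hausdorff groupoids.

The proof has two halves.
\begin{itemize}
\item In Section~\ref{sec:quant} we quantize an equivalence bimodule $P_1\leftarrow S\to P_2$ to a star product algebra $B$ on $S$ that receives commuting maps from $A_1$ and $A_2^\op$. In Section~\ref{sec:forward} we show that sending $M$ to the centralizer of $A_1$ in $M\otimes_{A_1}B$ is a semiclassical tensor equivalence. That section also contains the counterexample.
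\item Conversely, a tensor equivalence carries the quantization of $\Sigma(P_1)$ to an abstract algebra. In Section~\ref{sec:galois} we show that its classical limit $\cC$ satisfies the algebraic form of the axioms of a principal bibundle, and that $\cC$ is commutative under either hypothesis of the theorem. In Section~\ref{sec:reconstruction} we prove that the spectrum of $\cC$ is a manifold and an equivalence bimodule. The main difficulty there is that a commutative Fr\'echet algebra need not have any characters.
\end{itemize}

\medskip
\noindent\textbf{Link with earlier work.}
Monoidal equivalence of bimodule categories was studied for rings by Takeuchi \cite{Tak}. In his theory an Azumaya algebra is equivalent to its ground ring, just as a simply connected symplectic manifold is equivalent to a point. The idea that Harish-Chandra bimodules over $U(\mathfrak g)$ quantize the stack $[\mathfrak g^*/G]$ comes from shifted Poisson geometry \cite{CPTVV,Saf}, and it suggests the implication (a)$\Rightarrow$(b). Losev's description of Harish-Chandra bimodules over quantized symplectic singularities in terms of fundamental groups \cite{Los} points the same way. Xu \cite{Xu98} quantized the dual pairs $\mathfrak g^*\leftarrow M\to M/G$ that admit a quantum momentum map, and Bordemann \cite{Bor} found obstructions to quantizing general Poisson maps.

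Several of our tools are borrowed. The quantization of families in Section~\ref{sec:quant} is due to Kontsevich \cite{Kon01} and \v Severa \cite{Sev}. The induction in Lemma~\ref{lem:descent} is the commutant argument of \cite[Sec.~3.4]{BOW} with coefficients. Section~\ref{sec:galois} follows the theory of bi-Galois objects \cite{Sch}, and the counterexample rests on isocategorical groups \cite{EG,Gal}. The published result closest to Section~\ref{sec:reconstruction} that we know of is Trentinaglia's Tannaka duality \cite{Tre}, in which the groupoid is proper and the fibre functor is given.

\section{Harish-Chandra bimodules over star products}\label{sec:HC}

\subsection{Preliminaries}
Manifolds are Hausdorff, second countable and of pure dimension. Unless we say otherwise, vector spaces are real nuclear Fr\'echet spaces, linear and bilinear maps are continuous, and $\otimes$ is the completed tensor product. The letter $V$ always denotes such a space. Recall that $V\otimes\Cinf(P)=\Cinf(P,V)$ and that $V\otimes-$ preserves kernels \cite{Trv}. An $\R[[\lambda]]$-module $M$ is \textbf{topologically free} if it is isomorphic to some $V[[\lambda]]$. Its \textbf{classical limit} is $M_0=M/\lambda M$. A map of topologically free modules is invertible if and only if its classical limit is.

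A right module over an algebra $A$ is \textbf{projective} if it has the form $M=\varepsilon(V\otimes A)$ for an $A$-linear idempotent $\varepsilon$. Then $M\otimes_AN=\varepsilon(V\otimes N)$ for every left module $N$. All relative tensor products in this paper have a projective factor. A projective $\Cinf(P)$-module $E$ is the space of smooth sections of the family of fibres
\[
E_x=\varepsilon(x)V=E/\fm_xE,
\]
where $\fm_x$ is the ideal of $x\in P$. Its pullback along $f\colon Y\to P$ is $f^*E=E\otimes_{\Cinf(P)}\Cinf(Y)$.

\begin{lemma}\label{lem:proj}
\textup{(i)} For a submersion $S\to P$, the $\Cinf(P)$-module $\Cinf(S)$ is projective, and its pullback along $Y\to P$ is $\Cinf(Y\times_PS)$. In particular, projective $\Cinf(S)$-modules are projective over $\Cinf(P)$.

\textup{(ii)} Let $\cC$ be a unital $\Cinf(P)$-algebra that is projective as a module. If $\cC_x=0$, then some $h\in\fm_x$ is invertible in $\cC$. If no fibre is zero, there is a $\Cinf(P)$-linear map $\varphi\colon\cC\to\Cinf(P)$ with $\varphi(1)=1$.
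\end{lemma}

\begin{proof}
(i) Choose a locally finite family of functions $\chi_j$ with $\sum\chi_j^2=1$, each compactly supported in a product chart $U_j\times\R^n$ of the submersion. The maps $f\mapsto(\chi_jf)_j$ and $(f_j)\mapsto\sum\chi_jf_j$ exhibit $\Cinf(S)$ as a summand of $\Cinf(P,\prod_j\Cinf(\R^n))$. After pullback, the same formulas describe $\Cinf(Y\times_PS)$.

(ii) If $\cC=\fm_x\cC$, then $\cC=\fm_x^k\cC$ for all $k$, so the section $1$ vanishes to infinite order at $x$. It is then divisible by any function that is positive off $x$ and equals the squared Euclidean norm in a chart centered at $x$. If no fibre is zero, the section $1$ vanishes nowhere. Functionals on $V$ then give $\varphi$ locally, and we glue with a partition of unity.
\end{proof}

\subsection{Morita equivalence of Poisson manifolds}
Our conventions are $X_f=\{f,\cdot\}$ and, in the symplectic case, $i_{X_f}\omega=df$. An \textbf{equivalence bimodule} is a symplectic manifold $(S,\omega)$ with a complete Poisson map $J_1\colon S\to P_1$ and a complete anti-Poisson map $J_2\colon S\to P_2$. Both are required to be surjective submersions with connected and simply connected fibres, and $\ker dJ_2=(\ker dJ_1)^\omega$. The Poisson manifolds are \textbf{Morita equivalent} if such an $S$ exists.

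We use the following facts from \cite{Xu91,CF}. The groupoid $\Sigma(P)$ is an equivalence bimodule, with $J_1$ its target $t$ and $J_2$ its source $s$. For any equivalence bimodule, the Hamiltonian vector fields of the functions $J_i^*f$ generate commuting actions of $\Sigma(P_1)$ and $\Sigma(P_2)$. They make $J_2$ a principal $\Sigma(P_1)$-bundle and $J_1$ a principal $\Sigma(P_2)$-bundle.

Write $\gr(\pi)$ for the Dirac structure of $\pi$, $J^!$ for the pullback of Dirac structures, and $\tau_\omega(X,\xi)=(X,\xi+i_X\omega)$. An equivalence bimodule satisfies \cite{FM}
\begin{equation}\label{eq:dirac}
J_1^!\gr(\pi_1)=\tau_\omega J_2^!\gr(\pi_2).
\end{equation}
Indeed, both sides are equal to $\ker dJ_1\oplus\tau_\omega(\ker dJ_2)$.

A \textbf{representation} of $G=\Sigma(P)$ is a projective $\Cinf(P)$-module $E$ with a $\Cinf(G)$-linear map $s^*E\to t^*E$ whose fibre maps $E_{s(g)}\to E_{t(g)}$ define an action. Its derivative is
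\[
(\nabla_fm)(x)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}g_\epsilon^{-1}\cdot m(t(g_\epsilon)),
\]
where $g_\epsilon$ is the flow line of $X_{t^*f}$ through the unit $1_x$. Since the source fibres are connected, a module map is equivariant if and only if it commutes with the $\nabla_f$. Likewise, a section is invariant if and only if the $\nabla_f$ kill it. If $G$ acts on $S$ along a submersion $S\to P$, then $\Cinf(S)$ is a representation by Lemma~\ref{lem:proj}(i).

\subsection{The monoidal category}
Let $A$ be a star product algebra on an integrable Poisson manifold $P$, normalized by $[f,g]=\lambda\{f,g\}$ modulo $\lambda^2$.

\begin{definition}
A \textbf{Harish-Chandra bimodule} is an $A$-bimodule $M$, with $\R[[\lambda]]$ acting centrally, such that $M$ is topologically free, $[A,M]\subset\lambda M$, and $M_0$ is a representation of $\Sigma(P)$ whose derivative $\nabla_f$ is the classical limit of $\lambda^{-1}[f,\cdot]$. With bimodule maps as morphisms, these form the category $\HC(A)$.
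\end{definition}

For $P=\mathfrak g^*$, the last condition asks that the adjoint action of $\mathfrak g$ on $M_0$ integrate to the simply connected group, which explains the name.

\begin{lemma}
Harish-Chandra bimodules are projective as left and as right modules. The category $\HC(A)$ is monoidal under $\otimes_A$, and the classical limit is a monoidal functor.
\end{lemma}

\begin{proof}
Write $M_0=\varepsilon_0(V\otimes\Cinf(P))$. The ring $\operatorname{End}_A(V\otimes A)$ is $\lambda$-adically complete, so $\varepsilon_0$ lifts to an idempotent $\varepsilon$. Its image is topologically free, since $\varepsilon$ and $\varepsilon_0$ are conjugate over $\R[[\lambda]]$. A lift $V\to M$ of $v\mapsto\varepsilon_0(v\otimes1)$ induces an $A$-linear map $\varepsilon(V\otimes A)\to M$, which is invertible modulo $\lambda$. So $M$ is projective on the right, and similarly on the left. It follows that $M\otimes_AN$ is topologically free with classical limit $M_0\otimes_{\Cinf(P)}N_0$. Finally, $[f,m\otimes n]=[f,m]\otimes n+m\otimes[f,n]$.
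\end{proof}

The bimodules $V\otimes A$ belong to $\HC(A)$. Let $M^A=\{m\in M:[A,m]=0\}$. Then
\begin{equation}\label{eq:hom}
\operatorname{Hom}(V\otimes A,M)=\{\text{linear maps }V\to M^A\},
\end{equation}
so these objects record the topology of $M^A$.

\begin{definition}
A \textbf{tensor equivalence} $\Phi\colon\HC(A_1)\to\HC(A_2)$ is an $\R[[\lambda]]$-linear monoidal equivalence with isomorphisms $\Phi(V\otimes A_1)\cong V\otimes A_2$ that are natural and monoidal in $V$. It is \textbf{semiclassical} if $\Phi(B)_0$ is commutative whenever $B$ is an algebra in $\HC(A_1)$ with $B_0$ commutative.
\end{definition}

\section{Quantization of equivalence bimodules}\label{sec:quant}

A \textbf{Kontsevich star product} on $(P,\pi)$ is one whose Kontsevich class \cite{Kon03,BDW} is that of $\lambda\pi$. The first step towards Theorem~\ref{thm:main} is the following.

\begin{proposition}\label{prop:quant}
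Let $S$ be an equivalence bimodule between $P_1$ and $P_2$, and let $A_1,A_2$ be Kontsevich star product algebras. There are a star product algebra $B$ on $S$, a unital homomorphism $\alpha\colon A_1\to B$ and a unital anti-homomorphism $\beta\colon A_2\to B$, with commuting images and with classical limits $J_1^*$ and $J_2^*$.
\end{proposition}

An order-by-order construction would meet obstructions in the second cohomology of the fibres, as in \cite[Sec.~3]{BOW}. We avoid them by constructing a module supported on the graph of $J_1$.

\subsection{Families and their quantization}
Let $Z\to Y$ be a vector bundle, with vertical bundle $\Ver\subset TZ$. A \textbf{Hamiltonian family} on $Z$ is the germ along the zero section of a Dirac structure $L$ with $L\cap(\Ver\oplus\Ver^\circ)=0$. By \cite[Sec.~3]{Sev}, in a local trivialization these are the graphs of the solutions
\[
\sigma=\pi+\Gamma+\rho\qquad\text{of}\qquad d\sigma+\tfrac12[\sigma,\sigma]=0
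\]
in the forms on $Y$ with values in fibrewise polyvector fields. Here $\pi$ is a fibrewise bivector, $\Gamma$ is the one-form of an Ehresmann connection, and $\rho$ is a function-valued two-form. In particular,
\begin{equation}\label{eq:hor}
(X,0)\in L\quad\Longleftrightarrow\quad X\text{ is horizontal and }i_X\rho=0.
\end{equation}
Families can be pulled back along maps to $Y$. Families on $Z$ and $Z'$ have a sum on $Z\oplus Z'$. We need two examples.
\begin{itemize}
\item For a Poisson manifold $P$ with a Riemannian exponential map, $\exp^!\gr(\pi)$ is a family $\sigma_P$ on $TP$. It has $\rho=0$, and its parallel functions are the $\exp^*f$.
\item Let $N\to Y$ be a Euclidean vector bundle with a metric connection $\nabla$ of curvature $R$. Denote the points of $N\oplus N^*$ by $(n,k)$. The graph of the two-form $d\langle k,\nabla n\rangle$ is a family $\sigma_N$, with constant symplectic bivector, linear connection $\nabla$, and $\rho=\pm\langle k,Rn\rangle$.
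\end{itemize}

Let $\cO$ be the bundle of formal power series on the fibres of $Z$. A \textbf{quantum family} consists of a fibrewise star product on $\cO[[\lambda]]$, a connection $D$ by derivations, and an $\cO[[\lambda]]$-valued two-form $\varrho$, such that
\[
D^2=\lambda^{-1}[\varrho,\cdot],\qquad D\varrho=0 .
\]
An \textbf{equivalence} $(\Psi,\theta)$ of quantum families consists of an isomorphism $\Psi$ of algebra bundles and an $\cO[[\lambda]]$-valued one-form $\theta$ such that, after identifying the algebras by $\Psi$,
\begin{equation}\label{eq:equiv}
D'=D+\lambda^{-1}[\theta,\cdot],\qquad\varrho'=\varrho+D\theta+\lambda^{-1}\theta\star\theta .
\end{equation}

Let $\cU=(\cU_n)$ be Kontsevich's $L_\infty$-morphism on a vector space \cite{Kon03}. It is defined over $\R$ and is $GL$-equivariant. For $n\ge2$, the map $\cU_n$ vanishes when one argument is a linear vector field. If $\sigma$ is a Hamiltonian family, then $\sigma_\lambda=\lambda\pi+\Gamma+\lambda^{-1}\rho$ also solves the Maurer--Cartan equation. Take its Taylor series along the fibres, and form
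\[
\sum_{n\ge1}\frac1{n!}\,\cU_n(\sigma_\lambda,\dots,\sigma_\lambda).
\]
This has components of form degree $0,1,2$ only, so $\rho$ occurs at most once in each term and the series converges. It solves the Maurer--Cartan equation for polydifferential operators. This means that its components, the last one multiplied by $\pm\lambda$, form a quantum family $\cU(\sigma)$; compare \cite[Sec.~4]{Sev}. The listed properties of $\cU$ make it independent of the trivialization. Modulo $\lambda$ we have $D=d+\Gamma$ and $\varrho=\pm\rho$. The construction commutes with pullback.

The jets of a star product algebra $A$ on $P$ form a quantum family $\widehat A$ on $TP$, with the connection of $\sigma_P$ and with $\varrho=0$. Its parallel sections form the algebra $A$, and its de Rham complex is exact in positive degrees. By the construction of the Kontsevich class \cite[Sec.~2.2]{BDW}, if $A$ is a Kontsevich star product algebra, then
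\begin{equation}\label{eq:K}
\widehat A\text{ is equivalent to }\cU(\sigma_P),\text{ with }\Psi=\id\text{ and }\theta=0\text{ modulo }\lambda .
\end{equation}

Let $C\subset Z$ be a submanifold that contains the zero section, and let $I_C\subset\cO$ be its ideal. A \textbf{module supported on $C$} is a bundle $\cM$ of topologically free left modules, with an identification $\cM/\lambda\cM=\cO/I_C$ and a connection $D_\cM$ such that
\[
D_\cM(am)=(Da)m+aD_\cM m,\qquad\lambda D_\cM^2m=\varrho m .
\]
If $\theta$ takes values in $I_C$ modulo $\lambda$, then $D_\cM+\lambda^{-1}\theta$ is defined on $\cM$, and it makes $\cM$ a module over the family \eqref{eq:equiv}. In this case we say that the equivalence \textbf{transports} $\cM$.

\begin{lemma}\label{lem:kunneth}
\textup{(i)} $\cU(\sigma\oplus\sigma')=\cU(\sigma)\otimes\cU(\sigma')$.

\textup{(ii)} The quantum family $\cU(\sigma_N)$ has a module supported on $N\oplus0$.
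\end{lemma}

\begin{proof}
(i) Consider a Kontsevich graph with $m$ ground vertices, $n'\ge1$ aerial vertices decorated by $\sigma$, and $n''\ge1$ decorated by $\sigma'$. It can contribute only if no edge joins aerial vertices of different kinds. Its weight form is then pulled back along the map of configuration spaces
\[
C_{n'+n'',m}\to C_{n',m}\times C_{n'',m}.
\]
The dimension of the source exceeds that of the target by $2-m$. So the weight vanishes for $m<2$, and $D$ and $\varrho$ are additive. For $m=2$ only bivectors occur. Fixing the ground vertices at $0$ and $1$ shows that the weight is the product of the two weights, so the star product is the tensor product.

(ii) The product is the Moyal product, and $D=\nabla$ because the connection is linear. A graph correcting $\rho$ would have a constant bivector sending both of its edges to the vertex decorated by $\rho$, and there are no such graphs. Hence $\varrho=\pm\langle k,Rn\rangle$. Let $\cM$ consist of the power series in $n$ and $\lambda$, with the connection $\nabla$. The algebra acts on it in Weyl ordering, with $k$ acting as $\pm\lambda\,\partial/\partial n$. The operators $\lambda\nabla^2$ and $\varrho$ have the same commutators with the algebra. Both kill the generator $1$, since $\operatorname{tr}R=0$. So they are equal.
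\end{proof}

Call two pairs $(\sigma_0,C_0)$ and $(\sigma_1,C_1)$ on $Z$ \textbf{concordant} if they are the restrictions to $t=0,1$ of a pair $(L,C)$ on $Z\times[0,1]\to Y\times[0,1]$ with the following property. At each point of $C$, the vector $\partial_t$ has a lift $X$ tangent to $C$ with $(X,0)\in L$, and along the zero section this lift is tangent to the zero section.

\begin{lemma}\label{lem:conc}
For concordant pairs, there is an equivalence from $\cU(\sigma_1)$ to $\cU(\sigma_0)$ that transports modules supported on $C_1$ to modules supported on $C_0$. Modulo $\lambda$, its isomorphism $\Psi$ is a formal diffeomorphism of the fibres fixing their origins.
\end{lemma}

\begin{proof}
Quantize $L$, and write
\[
D=D_t+dt\,(\partial_t+\xi_t),\qquad\varrho=\varrho_t+dt\wedge\vartheta_t .
\]
By \eqref{eq:hor}, the classical limit of $\xi_t$ is a vector field that vanishes at the origin, so it has a formal flow. Solving the remaining linear equations order by order in $\lambda$, we obtain the parallel transport of $\partial_t+\xi_t$, which consists of algebra isomorphisms. Again by \eqref{eq:hor}, its classical limit takes $I_{C_0}$ to $I_{C_t}$, and $\vartheta_t$ takes values in $I_{C_t}$ modulo $\lambda$.

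After trivializing by this transport, $\xi_t=0$, and the product and the ideal do not depend on $t$. The $dt$-components of the two structure equations become $\dot D_t=\lambda^{-1}[\vartheta_t,\cdot]$ and $\dot\varrho_t=D_t\vartheta_t$. Integrating from $1$ to $0$ gives \eqref{eq:equiv} with $\theta=-\int_0^1\vartheta_t\,dt$. This form takes values in the ideal modulo $\lambda$.
\end{proof}

\subsection{A normal form along the graph}
Let $S$ be an equivalence bimodule and let $\overline S=(S,-\omega)$. Identify $S$ with the graph of $J_1$ in the Poisson manifold $W=P_1\times\overline S$. Put $Z=TW|_S$ and $N=\ker dJ_2$. Let $e_0\colon Z\to W$ be the product of the exponential maps, so that
\[
e_0^!\gr(\pi_W)=J_1^*\sigma_{P_1}\oplus\sigma_{\overline S}.
\]

\begin{lemma}\label{lem:normal}
There is an identification $Z=J_2^*TP_2\oplus N\oplus N^*$ under which the pairs
\[
\big(J_1^*\sigma_{P_1}\oplus\sigma_{\overline S},\ e_0^{-1}(S)\big)\qquad\text{and}\qquad\big(J_2^*\sigma_{P_2}\oplus\sigma_N,\ \{k=0\}\big)
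\]
are joined by two successive concordances.
\end{lemma}

\begin{proof}
Choose a complement $K\subset TS$ of $\ker dJ_1$. For $(p,z)$ near the graph, let $r(p,z)\in S$ be the endpoint of the $K$-horizontal lift at $z$ of the short geodesic from $J_1(z)$ to $p$. Then $r$ is a retraction onto the graph, $J_1r=\pr_{P_1}$, and $Z=TS\oplus K$ with $K=\ker dr$. By \eqref{eq:dirac},
\[
\gr(\pi_W)=\tau_{-\pr_S^*\omega}\,r^!J_1^!\gr(\pi_1)=\tau_{\Omega_W}(J_2r)^!\gr(\pi_2),\qquad\Omega_W=r^*\omega-\pr_S^*\omega .
\]
The form $\Omega_W$ pulls back to zero on the graph. So $\Omega_W=d\eta_W$ nearby, with $\eta_W$ vanishing at the points of the graph. The pairing $\langle k,n\rangle=\Omega_W(k,n)=-\omega(k,n)$ of $K$ with $N$ is perfect, because $N=(\ker dJ_1)^\omega$. We use it to identify $K$ with $N^*$. We also split $TS=J_2^*TP_2\oplus N$, and write the points of $Z$ as $(u,n,k)$.

\emph{First concordance.} Let $e_1\colon Z\to W$ be the exponential map of a metric for which the graph is totally geodesic, so that $e_1^{-1}(S)=\{k=0\}$. The maps $e_t=e_0\circ((1-t)\id+t\,e_0^{-1}e_1)$, with inverses taken fibrewise, define $e\colon Z\times[0,1]\to W$ near the zero section. The pair $(e^!\gr(\pi_W),e^{-1}(S))$ is a concordance, with $X$ the lift of $\partial_t$ tangent to the fibres of $e$.

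\emph{Second concordance.} Write $J_2re_1=\exp\circ u_0$ with $u_0\colon Z\to J_2^*TP_2$, and put $\eta_0=e_1^*\eta_W$. Put also $u_1=u$ and $\eta_1=\langle k,\nabla n\rangle$. On $Z\times[0,1]$ define
\[
\Theta=\exp\big((1-t)u_0+tu_1\big),\qquad\Omega=d\big((1-t)\eta_0+t\eta_1\big),\qquad L=\tau_\Omega\Theta^!\gr(\pi_2),
\]
and let $C=\{k=0\}$. The restrictions of $L$ to $t=0$ and $t=1$ are $e_1^!\gr(\pi_W)$ and $J_2^*\sigma_{P_2}\oplus\sigma_N$. Both $\eta_i$ vanish at the points of $C$, so $\Omega$ pulls back to zero on $C$. At the zero section, the vertical derivative of $\Theta$ is $(u,n,k)\mapsto u$, and $\Omega(k,n)=\langle k,n\rangle$.

We check that $L$ is a Hamiltonian family. Take a vertical vector $v=(u,n,k)$ at the zero section and a covector $\xi$ on $P_2$, with $u=\pi_2^\sharp\xi$, such that $\Theta^*\xi+i_v\Omega$ vanishes on vertical vectors. Evaluating on $N$ gives $k=0$. Evaluating on $J_2^*TP_2$ then gives $\xi=0$, hence $u=0$. Evaluating on $K$ finally gives $n=0$.

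The map $v\mapsto(d\Theta(v),\,i_v\Omega|_K)$, defined on vertical vectors tangent to $C$, is bijective at the zero section and hence near it. So $\partial_t$ has a unique lift $X$ tangent to $C$ with $d\Theta(X)=0$ and $i_X\Omega|_K=0$. As $i_X\Omega$ also vanishes on $TC$, it is zero, and so $(X,0)\in L$. On the zero section $\partial_t$ itself satisfies these conditions.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quant}}
Let $B$ be the opposite of a Kontsevich star product algebra on $\overline S$. Let $\cM$ be the tensor product of $J_2^*\widehat A_2$ with the module of Lemma~\ref{lem:kunneth}(ii). It is a module over $J_2^*\widehat A_2\otimes\cU(\sigma_N)$, supported on $\{k=0\}$. It also carries a commuting right action of $J_2^*\widehat A_2$, compatible with the connection.

By \eqref{eq:K} and Lemmas~\ref{lem:kunneth}--\ref{lem:normal}, we can transport $\cM$ to a module over $J_1^*\widehat A_1\otimes\widehat B^{\op}$ supported on the graph of $J_1$. The connection changes only by left multiplications, so it stays compatible with the right action of $J_2^*\widehat A_2$. It is now flat.

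The graph projects isomorphically onto $S$. Hence $\cM$ is free of rank one as a right $\widehat B$-module, generated by the section $m=1$. We make this generator parallel. Write $D_\cM m=mb$, with $b$ a $\widehat B$-valued one-form. By flatness, $b$ is closed modulo $\lambda$, so it equals some $Dh$ modulo $\lambda$. Replacing $m$ by $m\exp(-h)$ makes $b$ divisible by $\lambda$. If $b$ is divisible by $\lambda^j$ with $j\ge1$, its leading coefficient is again some $Dh$, and we replace $m$ by $m(1-\lambda^jh)$. In the limit $D_\cM m=0$.

This generator identifies the algebra of parallel $\widehat B$-linear endomorphisms of $\cM$ with $B$. Left multiplication by the jet of $a\in A_1$ and right multiplication by the jet of $c\in A_2$ are commuting endomorphisms of this kind. They define $\alpha(a)$ and $\beta(c)$. Modulo $\lambda$ and at the origin of the fibre over $z\in S$, they multiply by $a(J_1z)$ and $c(J_2z)$. So the classical limits are $J_1^*$ and $J_2^*$. Each coefficient of $\alpha(a)(z)$ or $\beta(c)(z)$ depends on a finite jet, so $\alpha$ and $\beta$ are continuous by the closed graph theorem.\qed

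\section{From equivalence bimodules to tensor equivalences}\label{sec:forward}

\subsection{Descent}
Let $A$ be a star product algebra on an integrable Poisson manifold $P$, and let $G=\Sigma(P)$.

\begin{lemma}\label{lem:descent}
Let $J'\colon S\to Q$ be a principal $G$-bundle whose moment map $J\colon S\to P$ is a submersion. Let $N\in\HC(A)$ have classical limit $N_0=E\otimes_{\Cinf(P)}\Cinf(S)$ for a representation $E$. Then the space $N_0^G$ of invariant sections is a projective $\Cinf(Q)$-module, and $J'^*(N_0^G)=N_0$. Moreover, $N^A$ is topologically free, with classical limit $N_0^G$.
\end{lemma}

\begin{proof}
Given a local section $\zeta$ of $J'$, the action identifies the invariant sections with $\zeta^*N_0$, and $N_0$ with $J'^*\zeta^*N_0$. A partition of unity on $Q$ then gives a $\Cinf(Q)$-linear projection $N_0\to N_0^G$. With Lemma~\ref{lem:proj}(i), this proves the first assertion. Under the identification $N_0=J'^*(N_0^G)$, the $\nabla_f$ are derivatives along the generating vector fields, which identify $J^*T^*P$ with $\ker dJ'$.

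Put $\delta_a=\lambda^{-1}[a,\cdot]$. Suppose that $n\in N$ satisfies $\delta_an\in\lambda^kN$ for all $a$, with $k\ge1$. Let $c(f)\in N_0$ be the class of $\lambda^{-k}\delta_fn$. The identities
\[
\delta_{a\star b}\,n=a\,\delta_bn+(\delta_an)\,b,\qquad[\delta_a,\delta_b]=\delta_{\lambda^{-1}[a,b]}
\]
show that $c$ is a derivation and a Lie algebra cocycle. So $c$ is a closed one-form along the fibres of $J'$, with values in $J'^*(N_0^G)$.

These fibres are source fibres of $G$, hence connected and simply connected. Over the domain of $\zeta$, the form $c$ therefore has a unique fibrewise primitive that vanishes along $\zeta$. It is smooth, by the Poincar\'e lemma with parameters applied along a finite chain of charts. It depends continuously on $c$ by the closed graph theorem. Gluing with a partition of unity on $Q$, we get a primitive $n'\in N_0$ that depends linearly and continuously on $c$. Then $\delta_a(n-\lambda^kn')\in\lambda^{k+1}N$.

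Starting from $N_0^G\subset N_0[[\lambda]]\cong N$ and iterating, we obtain a continuous linear lift $N_0^G\to N^A$. Every element of $N^A$ reduces to an invariant section, and $N^A\cap\lambda N=\lambda N^A$. So the lift extends to an isomorphism $N_0^G[[\lambda]]\to N^A$.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:forward}
In the situation of Proposition~\ref{prop:quant}, the functor
\[
F(M)=(M\otimes_{A_1}B)^{A_1}
\]
is a semiclassical tensor equivalence $\HC(A_1)\to\HC(A_2)$.
\end{theorem}

\begin{proof}
Through $\alpha$, the algebra $B$ is an object of $\HC(A_1)$ with classical limit $\Cinf(S)$. So Lemma~\ref{lem:descent} applies to $M\otimes_{A_1}B$. For $M=A_1$ it shows that $B^{A_1}$ is the algebra $A'=\beta(A_2)\cong A_2^\op$. By symmetry, $B^{A'}=\alpha(A_1)$.

Make $F(M)$ an $A_2$-bimodule by
\[
c\cdot(m\otimes b)\cdot c'=m\otimes\beta(c')\,b\,\beta(c).
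\]
It is topologically free, and its classical limit is the space of $\Sigma(P_1)$-invariant sections of $J_1^*M_0$. The groupoid $\Sigma(P_2)$ acts on this projective module through its action on $S$. The derivative of that action is $-X_{J_2^*c}$, which is the classical limit of $\lambda^{-1}[c,\cdot]$. Hence $F(M)\in\HC(A_2)$.

By Lemma~\ref{lem:descent}, the multiplication map
\begin{equation}\label{eq:triv}
F(M)\otimes_{A'}B\longrightarrow M\otimes_{A_1}B
\end{equation}
is invertible modulo $\lambda$, hence invertible. Exchanging the roles of $A_1$ and $A'$ gives a functor $F'(N)=(N\otimes_{A'}B)^{A'}$ in the opposite direction. By \eqref{eq:triv} and the projectivity of $M$,
\[
F'F(M)\cong(M\otimes_{A_1}B)^{A'}=M\otimes_{A_1}B^{A'}=M
\]
as $A_1$-bimodules, naturally in $M$. In the same way $FF'\cong\id$.

For $x=\sum m_i\otimes b_i\in F(M)$ and $y=\sum n_j\otimes b'_j\in F(N)$, put
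\[
x\cdot y=\sum m_i\otimes n_j\otimes b'_jb_i .
\]
This is well defined because $y$ commutes with $A_1$, and it commutes with $A_1$ because $x$ does. It gives associative and unital bimodule maps $F(M)\otimes_{A_2}F(N)\to F(M\otimes_{A_1}N)$. Modulo $\lambda$ they are the tensor product of invariant sections, so they are invertible. Also $F(V\otimes A_1)=V\otimes A_2$. Finally, if $M$ is an algebra, then $F(M)_0$ is a subalgebra of $J_1^*M_0$. So $F$ is semiclassical.
\end{proof}

\subsection{A counterexample}

\begin{proposition}\label{prop:counter}
There are closed symplectic four-manifolds that are not Morita equivalent, but whose categories of Harish-Chandra bimodules are tensor equivalent.
\end{proposition}

\begin{proof}
Let $P$ be connected and symplectic, with finite fundamental group $\Gamma$. Let $B$ be the lift of $A$ to the universal cover, which is a principal $\Sigma(P)$-bundle over a point. As in the previous proof, $M\mapsto(M\otimes_AB)^A$ is a monoidal functor, now to topologically free $\R[[\lambda]]$-modules with a $\Gamma$-action. By \eqref{eq:triv} and descent along the covering, it is an equivalence, with inverse $W\mapsto(W\otimes_{\R[[\lambda]]}B)^\Gamma$.

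By \cite{Gal}, there are non-isomorphic finite groups $\Gamma_1,\Gamma_2$ whose categories of finite-dimensional real representations are monoidally equivalent. By \cite{Sch}, the equivalence has the form $W\mapsto(W\otimes E)^{\Gamma_1}$ for a finite-dimensional bi-Galois algebra $E$. The same formula gives a tensor equivalence on topologically free modules. By \cite{Gom}, each $\Gamma_i$ is the fundamental group of a closed connected symplectic four-manifold. Morita equivalent connected symplectic manifolds have isomorphic fundamental groups \cite{Xu91}.
\end{proof}

\section{The algebra attached to a tensor equivalence}\label{sec:galois}

From now on $A_1,A_2$ are as in Theorem~\ref{thm:main}, $G_i=\Sigma(P_i)$, and $\Phi\colon\HC(A_1)\to\HC(A_2)$ is a tensor equivalence. We write $\otimes_i$ for the tensor product over $\Cinf(P_i)$.

Apply Proposition~\ref{prop:quant} to the equivalence bimodule $G_i$. This gives an algebra $R_i$ in $\HC(A_i)$ with classical limit $\Cinf(G_i)$. Its unit deforms $t^*$, and there is an anti-isomorphism $\beta_i\colon A_i\to R_i^{A_i}$ that deforms $s^*$. We put
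\[
B=\Phi(R_1),\qquad\cC=B_0 .
\]
Then $\cC$ is a $\Cinf(P_2)$-algebra and a representation of $G_2$, which acts by algebra isomorphisms.

\subsection{The Galois maps}
Let $m\colon G_1^{(2)}\to G_1$ be the groupoid multiplication.

\begin{proposition}\label{prop:galois}
\textup{(i)} There is a homomorphism from $\Cinf(P_1)$ to the center of $\cC$, whose image is the algebra of $G_2$-invariants. For $i=1,2$, the $\Cinf(P_i)$-module $\cC$ is projective and has no zero fibre.

\textup{(ii)} The map $\kappa_2\colon\cC\otimes_1\cC\to t^*\cC$ that sends $b\otimes b'$ to the section $g\mapsto(g\cdot b(sg))\,b'(tg)$ over $G_2$ is an isomorphism.

\textup{(iii)} There is a map $\mu\colon\Cinf(G_1)\to(\cC\otimes_2\cC)^{G_2}$, written $\mu(f)=f^{[1]}\otimes f^{[2]}$, such that
\[
\kappa_1\colon\Cinf(G_1)\otimes_1\cC\to\cC\otimes_2\cC,\qquad f\otimes b\mapsto f^{[1]}\otimes f^{[2]}b,
\]
is an isomorphism. Here $\Cinf(P_1)$ acts on $\Cinf(G_1)$ through $s$. For $f,k\in\Cinf(G_1)$ and $h\in\Cinf(P_1)$,
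\begin{equation}\label{eq:mu}
\begin{gathered}
\mu(fk)=k^{[1]}f^{[1]}\otimes f^{[2]}k^{[2]},\qquad f^{[1]}f^{[2]}=f|_{P_1},\\
\mu(t^*h)=h\otimes1,\qquad\mu(s^*h)=1\otimes h .
\end{gathered}
\end{equation}
There is an injective map $\mu_2\colon\Cinf(G_1^{(2)})\to\cC\otimes_2\cC\otimes_2\cC$ with
\begin{equation}\label{eq:cocycle}
\mu_2(f\otimes k)=f^{[1]}\otimes f^{[2]}k^{[1]}\otimes k^{[2]},\qquad\mu_2(m^*f)=f^{[1]}\otimes1\otimes f^{[2]} .
\end{equation}

\textup{(iv)} Each $h\in\Cinf(P_1)$ defines a $\Cinf(P_2)$-linear derivation $D_h$ of $\cC$, induced by $\lambda^{-1}[\beta_1(h),\cdot]$, and $(D_h\otimes\id)\mu(f)=-\mu(X_{t^*h}f)$.
\end{proposition}

\begin{proof}
By \eqref{eq:hom} and the Yoneda lemma, $\Phi$ induces isomorphisms of Fr\'echet spaces $M^{A_1}\cong\Phi(M)^{A_2}$. They are natural in $M$ and compatible with tensor products of elements. In particular, we may identify the algebra $B^{A_2}$ with $A'=\beta_1(A_1)$. An identity between morphisms that are built from such elements and from the product and unit of $R_1$ holds for $B$ as well. The same is true of divisibility by $\lambda$.

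The endomorphism $[\beta_1(h),\cdot]$ of $R_1$ is divisible by $\lambda$. So $\Cinf(P_1)$ maps to the center of $\cC$, and $D_h$ is defined. Elements that commute with $A_2$ reduce to $G_2$-invariants.

We claim that, for $N\in\HC(A_2)$, the right $A'$-module $W=(N\otimes_{A_2}B)^{A_2}$ is projective, and that multiplication is an isomorphism
\begin{equation}\label{eq:trivB}
W\otimes_{A'}B\longrightarrow N\otimes_{A_2}B .
\end{equation}
We may assume that $N=\Phi(M)$. Then $W=(M\otimes_{A_1}R_1)^{A_1}$ is projective by Theorem~\ref{thm:forward}, say $W=\varepsilon(V\otimes A')$. The maps $V\to W$ and $V\to V\otimes A'$ given by $\varepsilon$ induce, through \eqref{eq:hom} and the product of $R_1$, a morphism $V\otimes R_1\to M\otimes_{A_1}R_1$ and an idempotent of $V\otimes R_1$. By \eqref{eq:triv}, the morphism is an isomorphism on the image of the idempotent. The functor $\Phi$ takes both to their analogues for $B$, which proves the claim.

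Take $N=R_2$. By Lemma~\ref{lem:descent}, $W_0$ is the space of invariant sections of $t^*\cC$ over $G_2$. These are the sections $g\mapsto g\cdot b(sg)$ with $b\in\cC$. So $\cC$ is projective over $\Cinf(P_1)$, and the classical limit of \eqref{eq:trivB} is $\kappa_2$. This proves (ii).

Take $N=B$. Then $W=(R_1\otimes_{A_1}R_1)^{A_1}$. By Lemma~\ref{lem:descent}, $W_0$ consists of the functions $(g,g')\mapsto f(g^{-1}g')$ on pairs with a common target, for $f\in\Cinf(G_1)$. Let $\mu$ be the classical limit of the inclusion $W\subset B\otimes_{A_2}B$. Then the classical limit of \eqref{eq:trivB} is $\kappa_1$. Define $\mu_2$ in the same way from three factors. It is injective because $N^{A_2}\cap\lambda N=\lambda N^{A_2}$ for every $N$.

All operations in \eqref{eq:mu}, \eqref{eq:cocycle} and (iv) are classical limits of operations on centralizers that $\Phi$ preserves. For instance, $k^{[1]}f^{[1]}\otimes f^{[2]}k^{[2]}$ arises by inserting one central element between the two factors of another and multiplying. So it suffices to check these identities for $R_1$, where they are immediate. For (iv), note that inversion takes $X_{s^*h}$ to the right-invariant field $-X_{t^*h}$. This proves (iii) and (iv).

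Suppose that $\cC_p=0$ for some $p\in P_1$. By Lemma~\ref{lem:proj}(ii), some $h\in\fm_p$ is invertible in $\cC$. Then multiplication by $\beta_1(h)$ is an automorphism of $B$, and hence of $R_1$. This is absurd, since $s^*h$ has a zero.

Suppose that $\cC_x=0$ for some $x\in P_2$, and let $h\in\fm_x$ be invertible in $\cC$. Multiplication by $\beta_2(h)$ is a non-invertible endomorphism $\ell$ of $R_2$. The classical limit of $\ell\otimes\id_B$ is multiplication by $s^*h$ on $t^*\cC\cong s^*\cC$, which is invertible. But tensoring with $R_1$ reflects isomorphisms, as one sees by restricting to the units of $G_1$. Hence so does tensoring with $B$, a contradiction.

Finally, let $b\in\cC$ be $G_2$-invariant. Then $b\otimes1=1\otimes b$ in $\cC\otimes_1\cC$ by (ii). Applying the map $\cC\to\Cinf(P_1)$ of Lemma~\ref{lem:proj}(ii) to one factor gives $b\in\Cinf(P_1)$. This completes (i).
\end{proof}

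\subsection{Commutativity}
If $\Phi$ is semiclassical, then $\cC$ is commutative by definition. The next result treats the other case of Theorem~\ref{thm:main}. The operation $\triangleleft$ in its proof is the Miyashita--Ulbrich action of Hopf--Galois theory.

\begin{proposition}\label{prop:comm}
If the isotropy group of $G_1$ is torsion-free at a dense set of points, then $\cC$ is commutative.
\end{proposition}

\begin{proof}
Put $b\triangleleft f=f^{[1]}bf^{[2]}$. By \eqref{eq:mu}, this is an action of the algebra $\Cinf(G_1)$ on $\cC$. It is $G_2$-equivariant and linear over both $\Cinf(P_i)$. By Proposition~\ref{prop:galois}(i) and (iii), $\mu$ is an isomorphism onto $(\cC\otimes_2\cC)^{G_2}$. So there are operators $T_f$ on $\Cinf(G_1)$ with
\[
\mu(T_fk)=(k^{[1]}\triangleleft f)\otimes k^{[2]} .
\]
They are linear over $s^*\Cinf(P_1)$ and $t^*\Cinf(P_1)$. They satisfy $T_1=\id$, $T_{ff'}=T_{f'}T_f$ and $T_f1=t^*(f|_{P_1})$.

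Let $\triangleleft f$ act on the first factor in \eqref{eq:cocycle}. This gives $m^*T_f=(T_f\otimes\id)m^*$, and hence
\begin{equation}\label{eq:conv}
(T_fk)(g)=\big\langle r_{t(g)}(f),k(\,\cdot\,g)\big\rangle,\qquad\text{where }\langle r_p(f),k\rangle=(T_fk)(1_p).
\end{equation}
Write $m^*f$ as a convergent series $\sum f_i\otimes f'_i$. Then \eqref{eq:cocycle} also gives $(bb')\triangleleft f=\sum(b\triangleleft f_i)(b'\triangleleft f'_i)$, and hence
\begin{equation}\label{eq:coprod}
T_f(kk')=\sum(T_{f'_i}k)(T_{f_i}k').
\end{equation}

Let $H$ be the isotropy group at $p$. Since $t$ has constant rank on $s^{-1}(p)$, the ideal of $H$ in $\Cinf(G_1)$ is generated by $s^*\fm_p$ and $t^*\fm_p$. So the $r_p(f)$ are distributions on $H$. By \eqref{eq:conv} they form a unital convolution algebra $\mathcal D$. Since $\langle r_p(f),k\rangle$ is jointly continuous, the elements of $\mathcal D$ have bounded order and are supported in one compact set.

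By \eqref{eq:coprod}, the annihilator of $\mathcal D$ in $\Cinf(H)$ is an ideal. Its zero set $H'$ is compact and contains the support of every element of $\mathcal D$. A point $g$ belongs to $H'$ if and only if $\delta_g$ is in the weak closure of $\mathcal D$. That closure is an algebra, because convolution is separately weakly continuous. So $H'$ is a compact submonoid of $H$, hence a compact subgroup.

Suppose that $H$ is torsion-free. Then $H'$ is trivial, so $\mathcal D$ is a subalgebra of bounded degree in the enveloping algebra of the Lie algebra of $H$. By the Poincar\'e--Birkhoff--Witt theorem it consists of scalars. Thus $(T_fk)(1_p)=f(1_p)k(1_p)$. By density this holds for all $p$, and \eqref{eq:conv} gives $T_fk=t^*(f|_{P_1})\,k$.

The image of $\mu$ generates $\cC\otimes_2\cC$ as a right $\cC$-module, and $b\mapsto b\otimes1$ is injective by Lemma~\ref{lem:proj}(ii). It follows that $b\triangleleft f=b\,f|_{P_1}$ for all $b$. By \eqref{eq:mu}, the right $\cC$-linear map $a\otimes a'\mapsto aba'-baa'$ therefore vanishes on the image of $\mu$. So it is zero, and taking $a'=1$ gives $ab=ba$.
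\end{proof}

\section{Reconstruction of the equivalence bimodule}\label{sec:reconstruction}

In this section we assume that $\cC$ is commutative. The commutator of $B$ then induces a Poisson bracket on $\cC$, with $\{h,\cdot\}=D_h$ for $h\in\Cinf(P_1)$ and $\{f,\cdot\}=\nabla_f$ for $f\in\Cinf(P_2)$. The maps $\mu,\mu_2,\kappa_1,\kappa_2$ are algebra homomorphisms.

\subsection{The spectrum}
Let $S$ be the set of continuous unital homomorphisms $\cC\to\C$, with the topology of pointwise convergence. We regard the elements of the complexification $\cC_\C$ as functions on $S$. Restriction of characters gives maps $J_i\colon S\to P_i$. Call a subset of $S$ \textbf{bounded} if it is equicontinuous. Closed bounded sets are compact and metrizable. On bounded sets, the elements of completed tensor products define continuous functions, since they are uniform limits of finite sums.

\begin{lemma}\label{lem:char}
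Every compact subset of $P_2$ is the image under $J_2$ of a closed bounded subset of $S$.
\end{lemma}

We postpone the proof to Section~\ref{subsec:char}.

The groupoid $G_2$ acts on $S$ by transport of characters, and it preserves $J_1$. For $b\in\cC$ put $\hat b=\kappa_1^{-1}(b\otimes1)$. For $z\in S$ and $g\in G_1$ with $s(g)=J_1(z)$, define $gz\in S$ by $b(gz)=\hat b(g,z)$. Equivalently, $gz$ is the point with $J_2(gz)=J_2(z)$ and
\begin{equation}\label{eq:division}
\mu(f)(gz,z)=f(g)\qquad\text{for all }f\in\Cinf(G_1).
\end{equation}
By \eqref{eq:mu} and \eqref{eq:cocycle} this is an action of $G_1$. It commutes with that of $G_2$, because $\mu(f)$ is invariant. A compact set of arrows of $G_1$ moves a bounded set to a bounded set.

Let $p=J_1(z)$ and $x=J_2(z)$. Evaluate the last factor of $\kappa_1$ and of $\kappa_2$ at $z$. This shows that $b\mapsto(g\mapsto b(gz))$ defines isomorphisms
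\begin{equation}\label{eq:fibres}
(\cC_x)_\C\cong\Cinf\big(s_{G_1}^{-1}(p),\C\big),\qquad(\cC_p)_\C\cong\Cinf\big(s_{G_2}^{-1}(x),\C\big).
\end{equation}
The first takes $D_h$ to $-X_{t^*h}$, and the second takes $\nabla_f$ to $X_{t^*f}$. So $G_1$ acts freely and transitively on the fibres of $J_2$, and $G_2$ on those of $J_1$. The arrow that joins two points of a fibre depends continuously on them, on bounded sets. This follows from \eqref{eq:division} for $G_1$, and from the continuity of the functions $\kappa_2^{-1}(f)$ for $G_2$.

\begin{lemma}\label{lem:conj}
The algebra of functions $\cC_\C$ on $S$ is closed under complex conjugation.
\end{lemma}

\begin{proof}
Conjugation of characters preserves both $J_i$ and commutes with both actions. Hence $\bar z=\gamma(x)z$ for a unique element $\gamma(x)$ of the isotropy group $H$ of $G_2$ at $x=J_2(z)$. This element depends only on $x$, is central in $H$, and has square $1$. The section $\gamma\colon P_2\to G_2$ is continuous. Indeed, $\gamma\circ J_2$ is continuous on the compact sets of Lemma~\ref{lem:char}, and $J_2$ restricts to a quotient map on them.

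We show that $\gamma$ is smooth. It takes values in the fixed locus of the inversion of $G_2$, which is a submanifold. Let $v$ be tangent to this submanifold at $\gamma(x)$, with $ds(v)=0$. Then $dt(v)=0$, so $v$ is tangent to $H$. At a central involution, the inversion of $H$ has derivative $-\id$, so $v=0$. Thus $s$ embeds a neighbourhood of $\gamma(x)$ in the fixed locus. The continuous section $\gamma$ is locally inverse to this embedding, and so it is smooth.

For $b\in\cC$, the section $x\mapsto\gamma(x)^{-1}\cdot b(x)$ therefore belongs to $\cC$. Its value at $z$ is $b(\bar z)=\overline{b(z)}$.
\end{proof}

\begin{lemma}\label{lem:section}
Near every $x_0\in P_2$ there is a section $\zeta\colon U\to S$ of $J_2$ such that $b\circ\zeta$ is smooth for all $b\in\cC$.
\end{lemma}

\begin{proof}
Let $T\subset S$ be a closed bounded set whose image is a neighbourhood of $x_0$, and fix $z_0\in J_2^{-1}(x_0)$. By \eqref{eq:fibres} and Lemma~\ref{lem:conj}, there are real-valued functions $y=(y_1,\dots,y_n)$ in $\cC_\C$ that restrict to coordinates centered at $z_0$ on the manifold $J_2^{-1}(x_0)$.

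\emph{A continuous section.} The function $(g,z)\mapsto y(gz)$ and its derivatives in $g$ are jointly continuous when $z$ ranges over a bounded set. We apply the implicit function theorem with $z$ as a parameter. Near each $z_1\in T\cap J_2^{-1}(x_0)$, it gives a continuous map $z\mapsto g(z)$ on $T$, with $y(g(z)z)=0$ and $g(z_1)z_1=z_0$. Cover $T\cap J_2^{-1}(x_0)$ by finitely many small compact neighbourhoods of this kind. The resulting points $g(z)z$ form a closed bounded set $T'\subset\{y=0\}$. Its image is a neighbourhood of $x_0$, and $T'\cap J_2^{-1}(x_0)=\{z_0\}$.

Two points of $T'$ over the same $x$ near $x_0$ are both close to $z_0$. So they differ by an arrow close to a unit, and they coincide by the uniqueness part of the implicit function theorem. Hence, over a neighbourhood $U$ of $x_0$, the set $T'$ is the image of a continuous section $\zeta$. After shrinking $U$, the $y_j$ are coordinates on the fibre at each $\zeta(x)$.

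\emph{Smoothness.} Let $q_1,\dots,q_d\in\Cinf(P_2)$ be coordinates on $U$. Take $z=\zeta(x)$ and $b\in\cC_\C$. Apply Hadamard's lemma in the fibre, and then use $\cC_x=\cC/\fm_x\cC$. This gives $v,b_j,c_i\in\cC_\C$ with $v(z)=1$ and
\[
v\,(b-b(z))=\sum_jy_jb_j+\sum_i(q_i-q_i(x))\,c_i .
\]
Evaluating along $\zeta$ shows that $b\circ\zeta$ is differentiable at $x$, with partial derivatives $c_i(z)$. Applying a derivation $\delta$ of $\cC_\C$ gives
\begin{equation}\label{eq:cramer}
(\delta b)(z)=\sum_j(\delta y_j)(z)\,b_j(z)+\sum_i(\delta q_i)(z)\,\partial_i(b\circ\zeta)(x).
\end{equation}

There are $n+d$ derivations for which the matrix $(\delta y_j,\delta q_i)$ is invertible at $z_0$. Indeed, the $D_h$ kill the $q_i$ and span the tangent space of the fibre. By the second isomorphism in \eqref{eq:fibres}, the functionals $a\mapsto\{q_i,a\}(z_0)$ are linearly independent, so suitable derivations $\{a,\cdot\}$ supply the other $d$. Let $\Delta\in\cC_\C$ be the determinant of this matrix, and shrink $U$ so that $\Delta\circ\zeta$ has no zero. By \eqref{eq:cramer} and Cramer's rule,
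\[
\partial_i(b\circ\zeta)=(b'\circ\zeta)/(\Delta\circ\zeta)\qquad\text{for some }b'\in\cC_\C .
\]
So if all functions $b\circ\zeta$ are of class $C^k$, they are all of class $C^{k+1}$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:converse}
If $\cC$ is commutative, then $S$ is a manifold with $\cC_\C=\Cinf(S,\C)$, and it carries a symplectic form that makes it an equivalence bimodule between $P_1$ and $P_2$.
\end{theorem}

\begin{proof}
Let $\zeta$ be as in Lemma~\ref{lem:section}. The homomorphism $\zeta^*\colon\cC\to\Cinf(U,\C)$ is continuous by the closed graph theorem, and $J_1\zeta$ is smooth. Applying $\zeta^*$ to the last factor of $\kappa_1$ gives
\[
\cC\otimes_2\Cinf(U,\C)\cong\Cinf(G_1\times_{P_1}U,\C),
\]
through the bijection $(g,x)\mapsto g\zeta(x)$ onto $J_2^{-1}(U)$. By \eqref{eq:division}, two such sections differ by a smooth map to $G_1$. So $J_2$ is a smooth principal $G_1$-bundle, and $\cC_\C=\Cinf(S,\C)$. The manifold $S$ is Hausdorff because $G_1$ and $P_2$ are.

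The bracket of $\cC_\C$ is given by a complex Poisson bivector $\Pi$. By \eqref{eq:fibres}, the vector fields $D_h=\Pi^\sharp J_1^*dh$ and $\nabla_f=\Pi^\sharp J_2^*df$ are real, and they define injective bundle maps
\[
J_1^*T^*P_1\to\ker dJ_2,\qquad J_2^*T^*P_2\to\ker dJ_1 .
\]
In particular $J_1$ is a submersion. Both maps are bijective, since $\dim S=\dim P_1+\dim P_2$. The map $J_1$ is surjective because no fibre $\cC_p$ is zero. By \eqref{eq:fibres}, the fibres of each $J_i$ are diffeomorphic to source fibres, so they are connected and simply connected. The same identifications show that $D_h$ and $\nabla_f$ are complete whenever $X_h$ and $X_f$ are.

If $\Pi^\sharp\xi=0$, then $\xi$ annihilates all $D_h$. So $\xi=J_2^*\xi'$, and $\xi'=0$ by the injectivity above. Hence $\Pi$ is the inverse of a closed complex two-form. Its real part $\omega$ is closed and satisfies
\[
i_{D_h}\omega=J_1^*dh,\qquad i_{\nabla_f}\omega=J_2^*df .
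\]
A vector in the kernel of $\omega$ lies in $\ker dJ_2$ by the second equation, and is then zero by the first. So $\omega$ is symplectic, $D_h$ and $\nabla_f$ are Hamiltonian vector fields for it, and the fibres of $J_1$ and $J_2$ are symplectically orthogonal.

The unit $A_2\to B$ is a homomorphism and $\beta_1$ is an anti-homomorphism. So $J_2$ is Poisson and $J_1$ is anti-Poisson for $\omega$. Thus $(S,-\omega)$ is an equivalence bimodule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:quant} and Theorem~\ref{thm:forward} show that (a) implies (b), and (b) clearly implies (c). The algebra $\cC$ is commutative under (b). By Proposition~\ref{prop:comm}, it is also commutative under (c) and the assumption on isotropy. In both cases Theorem~\ref{thm:converse} gives (a). The last assertion is Proposition~\ref{prop:counter}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:char}}\label{subsec:char}
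Gelfand theory produces characters from submultiplicative seminorms. We obtain such seminorms from the next lemma, whose last step is a classical polarization argument; compare \cite{MRZ}. For a word $w$ in $1,\dots,l$, we write $D_w$ for the corresponding product of $D_1,\dots,D_l$. In this subsection, Fr\'echet spaces are complex and need not be nuclear.

\begin{lemma}\label{lem:sobolev}
Let $I$ be a commutative Fr\'echet algebra, possibly without unit, with continuous derivations $D_1,\dots,D_l$. Suppose that, for one seminorm $p$, the seminorms
\[
\|b\|_k=\max_{|w|\le k}p(D_wb),\qquad k\ge0,
\]
define the topology. Then every continuous seminorm is dominated by a multiple of a continuous submultiplicative one.
\end{lemma}

\begin{proof}
For every sufficiently large $d\ge1$ there is a constant $c$ with
\[
p(aa'a'')\le c\,\|a\|_d\|a'\|_d\|a''\|_d .
\]
It suffices to dominate $\|\cdot\|_d$. For $|w|\le d$ and $n\ge2d+2$, the Leibniz rule writes $D_w(b^n)$ as a sum of at most $n^d$ terms $b^{n-d}a$. Here $a$ is a product of $d$ factors $D_{w_i}b$ with $|w_i|\le d$, and there are finitely many such expressions $a$. Choose an absolutely convex neighbourhood $U$ of zero on which $c\|a\|_d\le1$ for all of them, and on which
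\begin{equation}\label{eq:powers}
\|b^n\|_d\le(16n)^{-d}
\end{equation}
for $1\le n<2d+2$. Then \eqref{eq:powers} holds on $U$ for all $n$, by induction. Indeed, for $n\ge2d+2$ we can write $n-d=n'+n''$ with $n',n''\ge n/4$, and then
\[
\|b^n\|_d\le n^d\,\|b^{n'}\|_d\,\|b^{n''}\|_d\le n^d(4n)^{-2d}=(16n)^{-d}.
\]
By polarization, $\|b_1\cdots b_n\|_d\le n^n/n!\le3^n$ for $b_i\in U$. So $\|\cdot\|_d\le1$ on the absolutely convex hull of all products of elements of $U/3$. This hull is a neighbourhood of zero that is closed under multiplication, and its gauge is the required seminorm.
\end{proof}

Let $K\subset P_2$ be compact and let $C(K)$ be the Banach algebra of continuous complex functions on it. Put $\cC_K=\cC\otimes_2C(K)$. The maps $\mu,\mu_2,\kappa_1$ and $D_h$ extend to this setting by base change. So does a map $\varphi\colon\cC\to\Cinf(P_2)$ as in Lemma~\ref{lem:proj}(ii), which exists by Proposition~\ref{prop:galois}(i). Define
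\[
u(f)=(\id\otimes\varphi)\mu(f)\in\cC_K,\qquad\Lambda=(\id\otimes\varphi)\kappa_1\colon\Cinf(G_1)\otimes_1\cC_K\to\cC_K .
\]
Choose $h_1,\dots,h_l$ whose differentials span $T^*P_1$. Put $D_i=D_{h_i}$ and $X_i=-X_{t^*h_i}$, so that the $X_i$ span $\ker ds$. Proposition~\ref{prop:galois} gives
\begin{equation}\label{eq:u}
u(1)=1,\qquad D_iu(f)=u(X_if),\qquad\widehat{D_ib}=X_i\hat b,\qquad\Lambda(f\hat b)=b\,u(f).
\end{equation}

\emph{Step 1: an ideal of elements with compact support.} The bilinear map $(f,Y)\mapsto(\varphi\otimes\varphi)(\mu(f)Y)$ is jointly continuous, with values in the Banach space $C(K)$. So there is a compact set $L\subset G_1$ such that it is zero whenever $f$ vanishes near $L$. Choose $\chi\in C_c^\infty(G_1)$ equal to $1$ near $L$, and put $e=u(\chi)$. Then
\begin{equation}\label{eq:insert}
(\varphi\otimes\varphi)(\mu(\chi)Y)=(\varphi\otimes\varphi)(Y)\qquad\text{for all }Y .
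\end{equation}
Taking $Y=a\otimes1$ gives $\varphi(ae)=\varphi(a)$. Hence $\varphi(e^n)=1$ for all $n$.

Let $L'$ be the compact set of products of two composable elements of $\supp\chi$, and put
\[
I=\{b\in\cC_K:\ b\,u(f)=0\text{ for all }f\text{ that vanish near }L'\}.
\]
This is a closed ideal, and it is stable under the $D_i$ by \eqref{eq:u}. It contains $e$. Indeed, if $f$ vanishes near $L'$, then \eqref{eq:insert} and \eqref{eq:cocycle} give, in leg notation,
\begin{align*}
e\,u(f)&=(\id\otimes\varphi\otimes\varphi)\big(\mu(\chi)_{12}\,\mu(\chi)_{23}\,\mu(f)_{13}\big)\\
&=(\id\otimes\varphi\otimes\varphi)\,\mu_2\big((\chi\otimes\chi)\,m^*f\big)=0 .
\end{align*}

\emph{Step 2: Lemma~\ref{lem:sobolev} applies to $I$.} Fix a continuous seminorm $r$ on $\cC_K$ with $\|\varphi(aa')\|\le r(a)r(a')$. Let $q$ be any continuous seminorm on $\cC_K$. Since $\Lambda(f\otimes a)=f^{[1]}\varphi(f^{[2]}a)$ and $\mu$ is continuous, there is a continuous seminorm $q'$ on $\Cinf(G_1,\C)$ with
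\begin{equation}\label{eq:estimate}
q(\Lambda(f\otimes a))\le q'(f)\,r(a).
\end{equation}
The point is that $r$ does not depend on $q$.

Choose finitely many functions $\psi$ whose sum is $1$ near $L'$, each compactly supported in a chart $U\times(-\pi,\pi)^n$ of $G_1$ in which $s$ is the first projection. By \eqref{eq:u},
\[
b=\sum_\psi\Lambda(\psi\hat b)\qquad\text{for }b\in I .
\]
Fix one $\psi$, with fibre coordinates $y$, and a cutoff $\psi'$ in its chart that equals $1$ near $\supp\psi$. The Fourier coefficients
\[
c_j(f)=(2\pi)^{-n}\int\psi'f\exp(-ij\cdot y)\,dy,\qquad j\in\mathbb Z^n,
\]
form an equicontinuous family of $\Cinf(P_1)$-linear maps. They induce an equicontinuous family $c_j\colon\Cinf(G_1)\otimes_1\cC_K\to\cC_K$. Multiplication by functions is jointly continuous. So there is a single continuous seminorm $p'$ such that, for every $f\in\Cinf(G_1)$,
\[
r(c_j(fY))\le\mathrm{const}_f\cdot p'(Y)\qquad\text{for all }j\text{ and }Y .
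\]
For each $k$, the operator $(1-\Delta_y)^k\circ\psi$ is a combination of the $X_w$ with $|w|\le2k$, with smooth coefficients. Integration by parts therefore gives
\[
r(c_j(\psi Y))\le\mathrm{const}_k\,(1+|j|^2)^{-k}\max_{|w|\le2k}p'(X_wY).
\]
On the other hand,
\[
\psi Y=\sum_j\psi'\exp(ij\cdot y)\otimes c_j(\psi Y),
\]
and $q'(\psi'\exp(ij\cdot y))$ grows at most polynomially in $j$. Take one seminorm $p'$ for all the $\psi$, and take $k$ large. By \eqref{eq:estimate} and \eqref{eq:u},
\[
q(b)\le\mathrm{const}\cdot\max_{|w|\le2k}p'\big(\widehat{D_wb}\big)\qquad\text{for }b\in I .
\]
So the hypothesis of Lemma~\ref{lem:sobolev} holds with $p(b)=p'(\hat b)$.

\emph{Step 3: the characters.} By Lemma~\ref{lem:sobolev}, $\varphi$ is continuous on $I$ for some continuous submultiplicative seminorm $\nu$. Let $x\in K$. Complete $I/\fm_xI$ for the quotient seminorm, obtaining a commutative Banach algebra. The functional $b\mapsto\varphi(b)(x)$ is bounded on it and takes the value $1$ on every $e^n$. So $e$ has spectral radius at least $1$.

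Hence there is a character $z$ of $I$ that kills $\fm_xI$, with $|z|\le\nu$ and $|z(e)|\ge1$. The formula $b\mapsto z(be)/z(e)$ defines a character of $\cC$ over $x$. It is bounded by the continuous seminorm $b\mapsto\nu(be)$, which does not depend on $x$. The characters over $K$ that satisfy this bound form the required set.\qed

\end{document}
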